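# The monodromy symplectomorphism at infinity and a Hubbard–Masur theorem in arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the behaviour at infinity of the monodromy map for logarithmic connections of any rank, with fixed generic exponents, on a punctured Riemann surface. The rescaled logarithms of the moduli of the Fock–Goncharov coordinates converge to a function of the spectral curve. This function is a homeomorphism from the whole Hitchin base, including singular and non-reduced curves, onto the space of tropical points. This extends the Hubbard–Masur theorem to arbitrary rank. As a consequence we prove, for these moduli spaces, the geometric P=W conjecture of L. Katzarkov, A. Noll, P. Pandit and C. Simpson.

## 1 Introduction

The monodromy map of a Fuchsian system is a symplectomorphism [Hi, AM, KSa]. Bertola and Korotkin [BK1, BK2] wrote the symplectic form in log-canonical form using the Fock–Goncharov coordinates [FG], and showed that the isomonodromic tau-function generates this map. The map itself is transcendental, and its asymptotic behaviour is the subject of WKB theory.

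Near infinity, the space of systems is approximated by a family of Jacobians over the space of spectral curves. A Fock–Goncharov chart is fibred by compact tori over a real vector space, the space of tropical points. In rank two, the two bases are the spaces of quadratic differentials and of measured foliations, and the Hubbard–Masur theorem [HM] identifies them. The same identification is expected in every rank, as part of the picture developed in [GMN, KSo, KNPS].

In higher rank, asymptotic results have been obtained along non-critical paths and for special families of spectral curves; see [KNPS, CL, Mo, LTW]. Spectral networks [GMN] predict the answer for generic smooth curves. To our knowledge, a homeomorphism between the two bases has not been established. Constructing it is the goal of this paper.

Let $C$ be a compact Riemann surface of genus $g$, and let $D=t_1+\dots+t_N$ be a reduced divisor. We consider connections on bundles of rank $n$ and degree $0$, written locally as
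$$\hbar\,\frac{d\Psi}{dz}=A(z)\Psi. \tag{1.1}$$
Here $A$ has simple poles on $D$, and its residue at $t_j$ has the same eigenvalues as $\hbar L_j$, where $L_j=\mathrm{diag}(\lambda_{j,1},\dots,\lambda_{j,n})$ is fixed. For $g=0$, $\hbar=1$ and the trivial bundle, (1.1) is a Fuchsian system. For every $\hbar\ne0$ the exponents are $L_j$, so the limit $\hbar\to0$ describes how connections with these exponents go to infinity.

We assume that $n\ge2$, $N\ge1$ and
$$n(2g-2)+(n-1)N\ge 2g. \tag{1.2}$$
Among hyperbolic surfaces, this excludes only rank two on the three-punctured sphere and on the once-punctured torus. The exponents have total sum zero and are *generic*:

- $\lambda_{j,a}-\lambda_{j,b}\notin\mathbb Z$ for $a\neq b$;
- for $0<r<n$, no sum containing $r$ exponents from each pole is an integer.

**The two spaces.** Let $\mathcal A=\bigcup_{\hbar\in\mathbb C}\mathcal A_\hbar$ be the moduli space of equations (1.1), described in Section 2. Points of $\mathcal A_0$ are Higgs fields with nilpotent residues. The coefficients of the spectral curve
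$$\det(\xi-A\,dz)=\xi^n+b_1\xi^{n-1}+\dots+b_n=0$$
define the Hitchin map
$$h:\mathcal A_0\to\mathcal B=\bigoplus_{k=1}^nH^0\big(C,K_C^k((k-1)D)\big)\simeq\mathbb C^d .$$
We write $r\cdot b=(r^kb_k)_k$.

Let $\mathcal M$ be the variety of local systems on $C\setminus D$ whose local monodromies are conjugate to $e^{2\pi iL_j}$. Denote by $\rho(x)\in\mathcal M$ the monodromy of $x\in\mathcal A_\hbar$, $\hbar\ne0$. An ideal triangulation gives Fock–Goncharov coordinates $X=(X_1,\dots,X_{2d})$ on an open torus in $\mathcal M$. A nonzero regular function on $\mathcal M$ is a Laurent polynomial $f=\sum f_mX^m$ on this torus. Put
$$f^{\rm trop}(y)=\max_{f_m\neq0}\langle m,y\rangle,\qquad y\in\mathbb R^{2d}.$$

**The limit of the monodromy map.**

**Theorem 1** (see Thm. 5.5). *There is a homeomorphism $w:\mathcal B\to\mathbb R^{2d}$, with $w(r\cdot b)=r\,w(b)$ for $r>0$, which has the following properties.*

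*(a) Fix any $y\in\mathbb R^{2d}$. For almost every $\theta\in(\mathbb R/2\pi\mathbb Z)^{2d}$, the points of $\mathcal A_{1/R}$ with monodromy $X=e^{Ry+i\theta}$ stay in a compact subset of $\mathcal A$ as $R\to+\infty$. All their limit points have spectral curve $w^{-1}(y)$.*

*(b) For every nonzero regular function $f$ on $\mathcal M$,*
$$\hbar\log|f\circ\rho|\longrightarrow f^{\rm trop}\circ w\circ h\quad\text{in }L^1_{\rm loc}(\mathcal A_0),\qquad\hbar\to+0 .$$
*In particular, $\hbar\log|X_i|\to w_i\circ h$.*

*(c) For every $b\in\mathcal B$, the number $f^{\rm trop}(w(b))$ is the maximum of $\limsup\hbar_\nu\log|f(\rho(x_\nu))|$ over all sequences $x_\nu\in\mathcal A_{\hbar_\nu}$, $\hbar_\nu\to+0$, converging to a point of $h^{-1}(b)$.*

*(d) The map $w\circ h$ sends the Liouville measure of $\mathcal A_0$ to a constant multiple of Lebesgue measure.*

Convergence in (b) is understood in holomorphic charts of $\mathcal A$ having $\hbar$ as one coordinate. No condition is imposed on the spectral curve or on its Stokes lines.

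**Conjecture of Katzarkov, Noll, Pandit and Simpson.** Let $\mathbb D$ be the dual complex of the boundary in a simple normal crossing compactification of $\mathcal M$. A neighbourhood of infinity in $\mathcal M$ has two natural maps, defined up to homotopy. One is a map $\kappa$ to $\mathbb D$. The other is a map $\sigma$ to the sphere $\mathbb S=(\mathcal B\setminus0)/\mathbb R_+$, induced by the Hitchin map. Both are recalled in Section 6.

**Conjecture** (geometric P=W, [KNPS, Si4]). *There is a homotopy equivalence $e:\mathbb D\to\mathbb S$ such that $e\circ\kappa$ is homotopic to $\sigma$.*

The conjecture was proved in the Painlevé cases in [NS], and for closed surfaces of genus one in [MMS]. Su [Su] proved that $\mathbb D$ has the homotopy type of $S^{2d-1}$ for the varieties considered here. Using his theorem, we establish the compatibility of the two maps.

**Theorem 2** (see Thm. 6.1). *The geometric P=W conjecture holds for $\mathcal M$.*

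**The method.** The proof does not use spectral networks. We first construct a map $\beta:\mathbb R^{2d}\to\mathcal B$. A growth estimate for a Fredholm determinant, related to the tau-function, shows that $\beta$ is Hölder continuous. The log-canonical form of the symplectic structure shows that $\beta$ preserves volume. If $\beta$ identified two points, these facts would contradict a lower bound valid for all plurisubharmonic functions.

In summary:

1. We show that the exponential growth rates of the monodromy determine the limiting spectral curve (Sec. 3).
2. We bound the growth of the inverse monodromy map and deduce Hölder continuity of its limit (Sec. 4).
3. We prove that this limit is a homeomorphism, and find the limit of the logarithmic derivatives of the tau-function (Sec. 5).
4. We prove the geometric P=W conjecture for $\mathcal M$ (Sec. 6).

Closed surfaces and non-generic exponents are not treated.

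## 2 Moduli spaces and log-canonical coordinates

Here we collect the known results used below.

### 2.1 Connections with a small parameter

A point of $\mathcal A$ is a stable parabolic $\hbar$-connection, for fixed generic parabolic weights. Its residue at $t_j$ preserves a full flag and acts on the successive quotients by $\hbar\lambda_{j,a}$. We use the following standard facts.

**(A1)** The variety $\mathcal A$ is smooth and quasi-projective, it carries a universal family, and $\hbar:\mathcal A\to\mathbb C$ is a smooth morphism. The group $\mathbb C^*$ acts by multiplying the connection, and $\lim_{s\to0}s\cdot x$ exists for every $x$. The fibres carry symplectic forms $\omega_\hbar$, holomorphic in $\hbar$, with $s^*\omega_{s\hbar}=s\,\omega_\hbar$. See [IIS, In, Al, Si3, CFW].

**(A2)** The variety $\mathcal M$ is smooth, affine and connected, of dimension $2d$ [HLR]. The monodromy map $\mathcal F:\mathcal A_1\to\mathcal M$ is biholomorphic. It identifies $\omega_1$ with a constant multiple $\omega$ of the Goldman form [In].

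**(A3)** The map $h$ is proper [Yo]. The variety $\mathcal A_0$ is connected, by (A1), (A2) and [HLR, I, Thm. B.1].

By (1.2), the bundle $K_C^n((n-1)D)$ has no base points. A general spectral curve is therefore smooth and totally ramified over $D$. The corresponding fibre of $h$ is isomorphic to its Jacobian [BNR]. Thus $h$ is surjective, with connected general fibre.

Let $\mathcal O$ be the countable ring generated over $\mathbb Z$ by the functions $\operatorname{tr}\rho(\gamma)$ on $\mathcal M$. Choose nonzero $f_1,\dots,f_l\in\mathcal O$ generating $\mathbb C[\mathcal M]$, and put $|\rho|=\max(1,|f_1(\rho)|,\dots,|f_l(\rho)|)$. Gronwall's inequality along fixed loops gives
$$|\hbar|\log|f(\rho(x))|\le \mathrm{const} \tag{2.1}$$
on compact subsets of $\mathcal A$, for each $f\in\mathbb C[\mathcal M]$.

Extend $h$ holomorphically in local charts of $\mathcal A$ and glue the extensions by a partition of unity. The differences of the local extensions are divisible by $\hbar$. We obtain a smooth map $\tilde h:\mathcal A\to\mathcal B$ such that
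$$\tilde h|_{\mathcal A_0}=h,\qquad \bar\partial\tilde h=O(\hbar)\ \text{ on compact sets}. \tag{2.2}$$

### 2.2 The Fock–Goncharov torus

**Proposition 2.1** ([FG, BK1, BK2]). *The variety $\mathcal M$ contains a Zariski open torus $\mathbb T=(\mathbb C^*)^{2d}$ on which $\omega$ has constant coefficients in the coordinates $\log X_i$. On $\mathbb T$, the monodromy matrices can be chosen to be Laurent polynomials in $X$.*

We explain how this form follows from the cited results. The ordered eigenvalues give flags at the punctures. The Fock–Goncharov coordinates parametrize an open torus of $PGL(n)$ local systems with flags, by explicit matrices. Fixing the ratios of the local eigenvalues cuts out finitely many cosets of a subtorus.

In the $SL(n)$ parametrization of [BK1, Sec. 5] and [BK2], the local eigenvalues are given by independent monomials, so they take all admissible values. Hence one of the cosets lifts to $\mathcal M$. Its preimage is a principal $(\mathbb C^*)^{2g}$-bundle over it, and is again a torus.

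The $PGL(n)$ part of $\omega$ is log-canonical by [BK1, Thm. 5.1] and [BK2]. The remaining part is a constant pairing of the forms $d\log\det\rho(\gamma)$. Each $\det\rho(\gamma)$ is invertible on $\mathbb T$, and is therefore a monomial.

Write $\operatorname{Log}X=(\log|X_i|)_i$ and
$$x_R(X)=R^{-1}\cdot\mathcal F^{-1}(X)\in\mathcal A_{1/R}.$$
Let $\mu_\hbar=|\omega_\hbar^d|^2$ be the Liouville measure, and let $d\theta$ have total mass one. By (A1), (A2) and Proposition 2.1, there is a constant $c_0>0$, independent of $R$, such that
$$(y,\theta)\mapsto x_R(e^{Ry+i\theta})\quad\text{sends}\quad c_0\,dy\,d\theta\quad\text{to}\quad\mu_{1/R}. \tag{2.3}$$

For every $y$ and every Laurent polynomial $f\neq0$,
$$R^{-1}\log|f(e^{Ry+i\theta})|\to f^{\rm trop}(y)\quad\text{for almost every }\theta. \tag{2.4}$$
Indeed, the leading coefficient is a nonzero trigonometric polynomial in $\theta$.

**Lemma 2.2.** *There is $c>0$ such that $\max_if_i^{\rm trop}(y)\ge c|y|$ for all $y$.*

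*Proof.* Otherwise the rational polyhedral cone $\{\max_i f_i^{\rm trop}\le0\}$ contains a primitive lattice vector. After a monomial change of coordinates, this vector is $(-1,0,\dots,0)$. The $f_i$ then contain no negative powers of $X_1$. So $\mathbb T\to\mathcal M$ extends to a morphism on $\mathbb C\times(\mathbb C^*)^{2d-1}$. The pullback of the regular form $\omega^d$ must be regular, but it has a pole at $X_1=0$. ∎

## 3 The spectral curve via growth of monodromy

### 3.1 Adapted norms

Let $F$ be a field with a non-Archimedean absolute value. Let $V$ be a rank $n$ local system over $F$ on $C\setminus D$.

**Definition 3.1.** A family of norms on the stalks $V_z$, given for $z$ outside a finite set, is *adapted to* $b\in\mathcal B$ if the following holds near each such point. The roots $\varphi_1,\dots,\varphi_n$ of the spectral polynomial, counted with multiplicity, are holomorphic 1-forms. Moreover, there are a basis of flat sections $s_i$ and primitives $S_i$ of $\varphi_i$ such that
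$$\Big\|\sum c_is_i\Big\|_z=\max_i|c_i|\,e^{\operatorname{Re}S_i(z)}. \tag{3.1}$$

A norm with an orthogonal basis induces norms on exterior powers and on extensions of scalars. By the ultrametric inequality, these do not depend on the orthogonal basis. In particular, an adapted family remains adapted over any valued extension of $F$.

**Lemma 3.2.** *If $V$ carries families adapted to $b$ and to $b'$, then $b=b'$.*

*Proof.* Let $\delta_r(z)$ be the logarithm of the operator norm of the identity of $\Lambda^rV_z$, from the first norm to the second. Locally, let $G$ be the constant matrix expressing the first basis in the second. Then
$$\delta_r(z)=\max_{|I|=|J|=r}\Big(\log|\det G_{IJ}|+\operatorname{Re}\sum_{i\in I}S'_i(z)-\operatorname{Re}\sum_{j\in J}S_j(z)\Big). \tag{3.2}$$
Thus $\delta_r$ is single-valued and subharmonic outside a finite set.

Its differential is bounded by $r(\max|\varphi_i|+\max|\varphi_i'|)$. The roots are bounded away from $D$. Since $b_k$ has poles of order at most $k-1$, they are $O(|z|^{-1+1/n})\,|dz|$ near a point of $D$. Integrating along radii shows that $\delta_r$ is bounded. It therefore extends subharmonically to $C$ and is constant.

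Fix a point $z_0$ and give $G_{ij}$ the size $|G_{ij}|e^{\operatorname{Re}(S_i'-S_j)(z_0)}$. Perform Gaussian elimination, always choosing a pivot $(i_r,j_r)$ of largest size. The elementary operations are isometries, and the sizes of the pivots do not increase. Hence, at $z_0$, the maximum in (3.2) is attained at
$$I_r=\{i_1,\dots,i_r\},\qquad J_r=\{j_1,\dots,j_r\}.$$

The corresponding harmonic function is at most the constant $\delta_r$, with equality at $z_0$. So it is constant, and $\sum_{I_r}\varphi_i'=\sum_{J_r}\varphi_j$ for every $r$. Subtracting consecutive identities gives $\varphi'_{i_r}=\varphi_{j_r}$. Hence $b=b'$. ∎

### 3.2 The WKB limit

Suppose $R_\nu\to+\infty$ and $x_\nu\in\mathcal A_{1/R_\nu}$ converges to $x\in\mathcal A_0$. Fix a non-principal ultrafilter.

Let $F$ be the ring of complex sequences $a_\nu$ with $|a_\nu|^{1/R_\nu}$ bounded, modulo those for which $|a|:=\lim|a_\nu|^{1/R_\nu}$ is zero. This is a non-Archimedean valued field. Apply the same construction to sequences of flat sections, using a Hermitian metric on the universal bundle. By Gronwall's inequality, we obtain a rank $n$ local system $V$ over $F$, with norms
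$$\|s\|_z=\lim|s_\nu(z)|^{1/R_\nu}.$$

**Lemma 3.3.** *This family is adapted to $h(x)$.*

*Proof.* Work near a point $z_0\notin D$ where the multiplicities of the roots are locally constant. In suitable holomorphic frames, the equations are $\Psi'=R_\nu A_\nu\Psi$ with $A_\nu\to A$ uniformly. We may take $A$ to be block diagonal, with one block for each distinct root.

Rotate the coordinate so that distinct eigenvalues of $A(z_0)$ have distinct real parts. By a constant conjugation, make the nilpotent parts small compared with the gaps between these real parts. Choose a small thin rhombus around $z_0$, with horizontal diagonal $[z_-,z_+]$.

Split the blocks at a gap as $E^+\oplus E^-$, where $E^+$ has the larger real parts. The flat subbundle equal to $E^+$ at $z_-$ is the graph of a map $T:E^+\to E^-$ satisfying
$$R_\nu^{-1}T'=A_\nu^{--}T-TA_\nu^{++}+A_\nu^{-+}-TA_\nu^{+-}T .$$
Along a segment from $z_-$ inside the rhombus, with arclength $s$, this gives
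$$R_\nu^{-1}\frac{d|T|}{ds}\le-c|T|+o(1)(1+|T|^2),\qquad c>0.$$
Thus $T\to0$ uniformly on the rhombus. Starting from $z_+$ gives, in the same way, a flat subbundle converging to $E^-$.

Intersecting these subbundles for adjacent gaps, we obtain a flat splitting that converges uniformly to the block decomposition. Its projections are uniformly bounded, so the limiting splitting of $V$ is orthogonal.

On one summand, remove the scalar factor $e^{R_\nu S_i}$. The equation becomes $u'=R_\nu(N(z)+o(1))u$, with $N(z)$ nilpotent. For any $\varepsilon>0$, a fixed path splits into finitely many arcs on each of which a constant conjugation makes $|N|<\varepsilon$. So the transport along the path, and its inverse, are $e^{o(R_\nu)}$. Bases of the summands that are orthonormal at $z_0$ now give (3.1). ∎

**Theorem 3.4.** *Let $\rho_\nu\in\mathcal M$ and $R_\nu\to+\infty$ satisfy $\log|\rho_\nu|=O(R_\nu)$. Put $x_\nu=R_\nu^{-1}\cdot\mathcal F^{-1}(\rho_\nu)$.*

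*(a) The sequence $x_\nu$ is relatively compact in $\mathcal A$.*

*(b) Suppose $v(f)=\lim|f(\rho_\nu)|^{1/R_\nu}$ exists for all $f\in\mathcal O$. Then $h$ has the same value at all limit points of $x_\nu$, and this value depends only on $v$. It is zero if and only if $v\le1$ on $\mathcal O$.*

*Proof.* We start with (b). Take two convergent sequences with the same $v$, and let $b,b'$ be their limiting spectral curves. They give local systems $V,V'$ over valued fields $F,F'$.

The images of $\mathcal O$ generate isometric subfields of $F$ and $F'$. Embed both fields in a common algebraically closed valued extension of this subfield. Over it, $V$ and $V'$ have the same traces. They are irreducible by genericity of the exponents, and hence isomorphic. Lemmas 3.2 and 3.3 give $b=b'$.

If $b=0$, the adapted norms are locally constant. The monodromy then preserves a norm, so $v\le1$.

Conversely, suppose $v\le1$. The monodromy matrices of $V$ span the matrix algebra, and the trace pairing is nondegenerate. Hence the monodromy group is bounded and preserves a norm. After passing to a spherically complete extension, we may choose an invariant norm with an orthogonal basis. This is a family adapted to $0$, so $b=0$ by Lemma 3.2.

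For (a), let $W\subset\mathcal A$ be a relatively compact open neighbourhood of $h^{-1}(0)$. We may assume $x_\nu\notin W$. Since $\lim_{s\to0}s\cdot x_\nu\in h^{-1}(0)$, there are $s_\nu\in(0,1]$ with $s_\nu\cdot x_\nu\in\partial W$. Along a subsequence, $s_\nu\to s$ and $s_\nu\cdot x_\nu\to x\in\mathcal A_0$, with $h(x)\ne0$.

If $s=0$, then $\log|\rho_\nu|=o(R_\nu/s_\nu)$. Part (b), applied to a further subsequence with scales $R_\nu/s_\nu$, gives $h(x)=0$. This is a contradiction. Hence $s>0$, and $x_\nu\to s^{-1}\cdot x$. ∎

In particular, for each $c$, the set
$$\{x_R(X):R\ge1,\ |\operatorname{Log}X|\le cR\}\quad\text{is relatively compact in }\mathcal A. \tag{3.3}$$
Since $\mathcal O$ is countable, (2.4) and Theorem 3.4 define a map $\beta:\mathbb R^{2d}\to\mathcal B$ such that, for every $y$,
$$\tilde h\big(x_R(e^{Ry+i\theta})\big)\to\beta(y)\quad\text{for almost every }\theta. \tag{3.4}$$
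Rescaling $R$ gives $\beta(ry)=r\cdot\beta(y)$.

**Remark 3.5.** An adapted family is a harmonic map to a Euclidean building, written in terms of norms. The limiting construction comes from Parreau [Pa] and from [KNPS], and Lemma 3.2 is a form of uniqueness for harmonic maps. In rank two, Wolf [Wo] described the Hubbard–Masur map in this way, using trees. The splitting in Lemma 3.3 is the classical block diagonalization of WKB theory.

## 4 Growth of the inverse monodromy map via a Fredholm determinant

### 4.1 The determinant

Put $\ell(X)=1+|\operatorname{Log}X|$. Let $\mathcal E$ be the ring of holomorphic functions $G$ on $\mathbb T$ with $\log|G|\le\mathrm{const}\cdot\ell^2$.

**Proposition 4.1.** *For every rational function $q$ on $\mathcal A_1$, the function $q\circ\mathcal F^{-1}$ is a quotient of two elements of $\mathcal E$.*

*Proof.* Cover $C$ by finitely many coordinate discs $U_a$, each contained in a slightly larger concentric disc $U_a'$. Arrange that each puncture is the centre of one disc and lies outside the closures of all the other $U_a'$. Let $U_0'$ contain no puncture, and let $z_0$ be its centre.

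Let $E_X$ be the bundle underlying $\mathcal F^{-1}(X)$. On discs without punctures, use flat frames. At $t_j$, multiply a multivalued flat frame by $(z-t_j)^{-\mathbf L_j}$. Here $\mathbf L_j$ has eigenvalues $\lambda_{j,a}$, and $e^{2\pi i\mathbf L_j}$ is the local monodromy. The spectral projections of $\mathbf L_j$ are fixed polynomials in that monodromy matrix. So the transition matrices are Laurent polynomials in $X$.

Fix $X^0\in\mathbb T$. Twist all the $E_X$ by one divisor, disjoint from $\overline{U_0'}$, so that at $X^0$ the twisted bundle is globally generated and has $H^1=0$. Denote its transition matrices by $g_{ab}(z,X)$.

Let $\mathcal H$ be the direct sum of the Hilbert spaces of square-integrable holomorphic maps $U_a\to\mathbb C^n$. Choose a partition of unity $\chi_b$ subordinate to $\{U_b\}$, and set
$$(P(X)s)_a(z)=\frac1{2\pi i}\oint_{\partial U_a'}\sum_b\chi_b(u)g_{ab}(u,X)s_b(u)\frac{du}{u-z},$$
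$$(\delta(X)s)_{ab}=s_a-g_{ab}s_b\in L^2(U_a\cap U_b).$$
The global sections form $\ker\delta(X)$. They satisfy $P(X)s=s$ by Cauchy's formula.

Let $r=\dim\ker\delta(X^0)$. Choose $r$ Taylor coefficients of the components of $s_0$ at $z_0$ so that the resulting map $\mathrm{ev}:\mathcal H\to\mathbb C^r$ is bijective on $\ker\delta(X^0)$. Then $(\delta(X^0),\mathrm{ev})$ is injective.

The operator $1-P(X^0)$ is Fredholm of index zero. Choose a finite-rank operator $Q$, with values in a complement of its range, such that $Q\circ(\delta(X^0),\mathrm{ev})$ maps its kernel onto that complement. Then
$$S(X)=1-P(X)+Q\circ(\delta(X),\mathrm{ev})$$
is invertible at $X^0$.

The operator $P(X)$ factors through restriction from larger concentric discs, and the rank of $Q$ is fixed. Hence the singular values of $S(X)-1$ satisfy $\sigma_j\le e^{c_1\ell-c_2j}$, with $c_1,c_2>0$. Put $\Delta=\det S$. Both $\Delta$ and $\Delta S^{-1}$ are holomorphic on $\mathbb T$, and
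$$|\Delta|,\ \|\Delta S^{-1}\|\le\prod_j(1+\sigma_j)\le e^{\mathrm{const}\cdot\ell^2}. \tag{4.1}$$

For $X$ near $X^0$, there are unique global sections $s^{(i)}$ with $\mathrm{ev}(s^{(i)})=e_i$. They satisfy $s^{(i)}=S(X)^{-1}Q(0,e_i)$. By (4.1), all their Taylor coefficients at $z_0$ lie in $\Delta^{-1}\mathcal E$.

These coefficients are covariant derivatives of sections. They are therefore rational functions on the irreducible variety of connections equipped with a frame at $z_0$. They separate points of a Zariski open subset, because analytic continuation of the $s^{(i)}_0$ determines the monodromy matrices in that frame. So they generate the function field.

Write $q$ as a quotient of polynomials in these coefficients. After a generic small constant conjugation of the monodromy matrices, the denominator does not vanish identically on $\mathbb T$. The construction above applies equally to the conjugated matrices, and the assertion follows. ∎

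**Remark 4.2.** For $g=0$, one can omit the twist and take $\mathrm{ev}(s)=s_0(z_0)$. Then $\Delta$ vanishes on the Malgrange divisor, the zero set of the tau-function. Describing this divisor by a Fredholm operator goes back to Malgrange [Ma]. What we need is the exponent $2$ in (4.1).

### 4.2 Hölder continuity

Embed $\mathcal A$ in a projective space and use the Fubini–Study metric. Write $\log X_i=\zeta_i=u_i+i\theta_i$, and let $\langle\cdot\rangle$ denote the mean over $\theta$.

**Lemma 4.3.** *For each $c$, there is $c'$ with the following property for all large $R$. If $I\subset\{|u|\le cR\}$ is a segment parallel to the $u_i$-axis, then*
$$\int_I\big\langle|\partial_{\zeta_i}x_R|^2\big\rangle\,du_i\le c'R .$$

*Proof.* The map $(\hbar,x)\mapsto\hbar\cdot x$ on $\mathbb C^*\times\mathcal A_1$ is algebraic. By Proposition 4.1, $x_R(X)$ has homogeneous coordinates $G(1/R,X)$, where $G$ is a vector of polynomials in $\hbar$ with coefficients in $\mathcal E$. These coordinates may have common zeros. Dividing by a power of $\hbar$, we may assume $G(0,\cdot)\not\equiv0$.

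The function $p_R(u)=\langle\log|G(1/R,X)|^2\rangle$ is convex, and $p_R(u)\le\mathrm{const}\,(1+|u|)^2$. Apply the sub-mean inequality near a point where $G(0,\cdot)\ne0$. It shows that $p_R\ge-\mathrm{const}$ somewhere in a fixed bounded set. By convexity, $|p_R|=O(R^2)$ for $|u|\le2cR$. Hence its slopes are $O(R)$ for $|u|\le cR$.

In the sense of distributions,
$$\partial_{\zeta_i}\bar\partial_{\zeta_i}\log|G|^2\ge|\partial_{\zeta_i}x_R|^2,$$
since common zeros contribute a positive measure. Averaging gives $\frac14\partial_{u_i}^2p_R\ge\langle|\partial_{\zeta_i}x_R|^2\rangle$. Integration over $I$ proves the lemma. ∎

**Theorem 4.4.** *The map $\beta$ is locally Hölder continuous with exponent $1/2$.*

*Proof.* Put $\beta_R(u)=\langle\tilde h\circ x_R\rangle$. By (3.3) and (3.4), $\beta_R(Ry)\to\beta(y)$ for every $y$. The mean of a $\theta_i$-derivative is zero, so
$$\partial_{u_i}\beta_R=2\big\langle\bar\partial_{\zeta_i}(\tilde h\circ x_R)\big\rangle .$$
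The map $x_R$ is holomorphic. By (2.2) and (3.3), the right side is bounded by $\mathrm{const}\cdot R^{-1}\langle|\partial_{\zeta_i}x_R|\rangle$.

Suppose $y,y'$ lie in a fixed cube and differ only in the $i$-th coordinate. The Cauchy–Schwarz inequality and Lemma 4.3 give
$$|\beta_R(Ry)-\beta_R(Ry')|\le\mathrm{const}\cdot R^{-1}\,(R|y-y'|)^{1/2}R^{1/2}=\mathrm{const}\cdot|y-y'|^{1/2}.$$
Let $R\to\infty$, and then change one coordinate at a time. ∎

## 5 The Hubbard–Masur homeomorphism

Here we study the direct monodromy map and compare its limit with $\beta$.

### 5.1 Plurisubharmonic limits

**Lemma 5.1.** *Let $0\ne f\in\mathbb C[\mathcal M]$. Every sequence $\hbar_\nu\to+0$ has a subsequence along which $\hbar\log|f\circ\rho|\to U_f\circ h$ in $L^1_{\rm loc}(\mathcal A_0)$, where $U_f\not\equiv-\infty$ is plurisubharmonic on $\mathcal B$.*

*Proof.* In each chart, the functions are plurisubharmonic and locally uniformly bounded above, by (2.1). Along a subsequence, they either converge in $L^1_{\rm loc}$ or tend to $-\infty$ locally uniformly [Hö2, Thm. 3.2.12]. Since $\mathcal A_0$ is connected, the same alternative holds in all charts.

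Choose $x\in\mathcal A_1$ with $f(\rho(x))\ne0$. The points $\hbar\cdot x$ converge in $\mathcal A$, and the values of our functions at these points tend to zero. This excludes the second alternative.

The limit is plurisubharmonic on $\mathcal A_0$, hence constant on every smooth connected fibre of $h$. It descends to a plurisubharmonic function on a Zariski open subset of $\mathcal B$. By properness of $h$, this function is locally bounded above on $\mathcal B$, so it extends plurisubharmonically. ∎

Write $X_i=p_i/q_i$ with $p_i,q_i\in\mathbb C[\mathcal M]$. Fix a subsequence along which Lemma 5.1 holds for a given $f$, for the generators $f_i$, and for all $p_i,q_i$. Put $w_i=U_{p_i}-U_{q_i}$. For now, $w$ is defined only almost everywhere.

### 5.2 Conservation of volume

Let $\mu_{\mathcal B}=h_*\mu_0$. This measure has full support.

**Lemma 5.2.** *For Borel sets $S$ in a fixed compact subset of $\mathcal B$, one has $\mu_{\mathcal B}(S)\le\mathrm{const}\cdot\operatorname{Leb}(S)^a$ for some $a>0$.*

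*Proof.* Cover the preimage of the compact set by finitely many relatively compact charts with algebraic local coordinates $(z',z'')\in\mathbb C^d\times\mathbb C^d$. Choose them so that $J=\det(\partial h/\partial z')\not\equiv0$.

The map $(h,z'')$ has boundedly many preimages in $\{J\ne0\}$. So the part of $h^{-1}(S)$ where $|J|\ge\eta$ has volume $O(\eta^{-2}\operatorname{Leb}(S))$. The set $\{|J|<\eta\}$ has volume $O(\eta^{a'})$ for some $a'>0$, since $J$ is holomorphic. Take $\eta=\operatorname{Leb}(S)^{1/4}$, or let $\eta\to0$ if $S$ is null. ∎

**Proposition 5.3.** *We have $\mu_{\mathcal B}=c_0\,\beta_*dy$, and $U_f(\beta(y))=f^{\rm trop}(y)$ for almost every $y$.*

*Proof.* Let $\psi\ge0$ be a continuous function with compact support on $\mathcal B\times\mathbb R^{2d}\times\mathbb R$. We compute the limit of
$$\int_{\mathcal A_\hbar}\psi\big(\tilde h,\ \hbar\operatorname{Log}X,\ \hbar\log|f|\big)\,d\mu_\hbar$$
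in two ways. By (3.3), the integrands are supported in one compact subset of $\mathcal A$.

First, in charts of $\mathcal A$, the densities of $\mu_\hbar$ converge uniformly, and the arguments of $\psi$ converge in measure by Lemma 5.1. Second, we may change variables by (2.3), and apply (2.4), (3.4) and dominated convergence. Comparing the two results gives
$$\int_{\mathcal B}\psi\big(b,w(b),U_f(b)\big)\,d\mu_{\mathcal B}=c_0\int_{\mathbb R^{2d}}\psi\big(\beta(y),y,f^{\rm trop}(y)\big)\,dy .$$

Thus the two measures on $\mathcal B\times\mathbb R^{2d}\times\mathbb R$ coincide. Since $w$ and $U_f$ are finite $\mu_{\mathcal B}$-almost everywhere, projecting to $\mathcal B$ gives the first assertion. The left measure is carried by the set where the last coordinate equals $U_f(b)$, which gives the second. ∎

### 5.3 Singular spectral curves

Proposition 5.3 shows that $\beta$ is injective outside a null set. It could still collapse a set onto one spectral curve, for instance a singular one. The next lemma rules this out.

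**Lemma 5.4.** *Let $U$ be plurisubharmonic near $b_0\in\mathbb C^d$, with $U(b_0)>-\infty$, and let $\delta>0$. Then*
$$S_r=\{b:\ |b-b_0|<r,\ U(b)<U(b_0)-\delta\}$$
*has Lebesgue measure $O(r^p)$ as $r\to0$, for every $p$.*

*Proof.* The function $M(r)=\max_{|b-b_0|\le r}U$ is convex in $\log r$ and decreases to $U(b_0)$ as $r\to0$. For small $r$,
$$M(5r)-M(r)\le\frac{2\log5}{|\log r|}\big(M(\sqrt r)-M(r)\big).$$
Hence $\varepsilon(r):=M(5r)-M(r)+r$ is $o(1/|\log r|)$.

Choose $b_r$ with $|b_r-b_0|\le r$ and $U(b_r)=M(r)$. The function
$$V(z)=\frac{U(b_r+4rz)-M(r)}{\varepsilon(r)}$$
is plurisubharmonic in the unit ball, with $V(0)=0$ and $V<1$. For such functions, $\int_{|z|<1/2}e^{-V}$ is bounded by a constant depending only on $d$ [Hö1, 4.4.5].

The set $S_r$ corresponds to a subset of $\{|z|<1/2\}$ on which $V<-\delta/\varepsilon(r)$. Therefore $\operatorname{Leb}(S_r)\le\mathrm{const}\cdot r^{2d}e^{-\delta/\varepsilon(r)}$. ∎

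**Theorem 5.5.** *The identity $U_f\circ\beta=f^{\rm trop}$ holds everywhere. The map $\beta$ is a homeomorphism, and its inverse $w$ satisfies Theorem 1.*

*Proof.* The functions $\beta$ and $f^{\rm trop}$ are continuous, and $U_f$ is upper semicontinuous. So Proposition 5.3 implies
$$U_f(\beta(y))\ge f^{\rm trop}(y)\quad\text{for all }y. \tag{5.1}$$

Suppose $U_f(b_0)>f^{\rm trop}(y_0)+2\delta$, where $b_0=\beta(y_0)$ and $\delta>0$. Consider a small ball $|y-y_0|<s$. By Theorem 4.4, its image lies in $\{|b-b_0|<r\}$, with $r=\mathrm{const}\cdot\sqrt s$. For almost every $y$ in this ball,
$$U_f(\beta(y))=f^{\rm trop}(y)<U_f(b_0)-\delta .$$
Thus almost all of the ball maps into the set $S_r$ of Lemma 5.4. Conservation of volume and Lemma 5.2 give
$$s^{2d}\le\mathrm{const}\cdot\mu_{\mathcal B}(S_r)\le\mathrm{const}\cdot\operatorname{Leb}(S_r)^a .$$
The right side decays faster than every power of $s$, a contradiction. Hence equality holds in (5.1).

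Applying this to $p_i$ and $q_i$ gives, for every $y$,
$$U_{p_i}(\beta(y))-U_{q_i}(\beta(y))=p_i^{\rm trop}(y)-q_i^{\rm trop}(y)=y_i .$$
So $\beta$ is injective. By Lemma 2.2, $c|y|\le\max_iU_{f_i}(\beta(y))$, so $\beta$ is proper. Its image is closed and carries the measure $\mu_{\mathcal B}$, which has full support. Thus $\beta$ is a homeomorphism, with inverse $w$.

It follows that $U_f=f^{\rm trop}\circ\beta^{-1}$ is continuous and independent of the subsequence. This proves Theorem 1(b). Part (a) is (3.3) together with (3.4), and part (d) is Proposition 5.3. In (c), the upper bound follows from (b) by Hartogs' lemma [Hö2, Thm. 3.2.13]. By (2.4), it is attained along a convergent subsequence of the family in (a) with $y=w(b)$. ∎

### 5.4 Fuchsian systems and the tau-function

Let $g=0$ and $\operatorname{tr}L_j=0$. For $X$ outside the Malgrange divisor, let $A(z;X)=\sum_jA_j/(z-t_j)$ be the Fuchsian system with monodromy $X$. Write
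$$\det(\xi-A\,dz)=\xi^n+\sum_ka_k(X)\xi^{n-k}.$$

**Corollary 5.6.** *For $X=e^{Ry+i\theta}$, locally in measure with respect to $(y,\theta)$,*
$$R^{-k}a_k(X)\to\beta(y)_k,\qquad R^{-2}\,\frac{\partial\log\tau}{\partial t_j}\to-\operatorname*{res}_{z=t_j}\frac{\beta(y)_2}{dz}.$$

*Proof.* The locus $\Theta\subset\mathcal A$ of non-trivial bundles is Zariski closed. It does not contain $\mathcal A_0$, since a general line bundle of the appropriate degree on a smooth spectral curve has trivial direct image. So, within a compact set, small neighbourhoods of $\Theta$ have uniformly small $\mu_\hbar$-measure as $\hbar\to0$.

Outside $\Theta$, the coefficients of the characteristic polynomial are continuous and extend $h$. The first assertion now follows from (2.3), (3.3) and (3.4). The second follows from $\partial_{t_j}\log\tau=\frac12\operatorname{res}_{t_j}\operatorname{tr}A^2\,dz$. ∎

## 6 The geometric P=W conjecture

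We first recall the two maps.

The quotient $(\mathcal A\setminus h^{-1}(0))/\mathbb R_+$ is compact and Hausdorff, by Simpson's compactification [Si2, Sec. 11]. Extend $[h]:\mathcal A_0\setminus h^{-1}(0)\to\mathbb S$ to a continuous $\mathbb R_+$-invariant map $\sigma$ on an invariant neighbourhood. This neighbourhood contains the complement of a compact set in $\bigcup_{0\le\hbar\le1}\mathcal A_\hbar$. Restriction to $\mathcal A_1\simeq\mathcal M$ gives the map $\sigma$ of the Introduction.

Under any topological trivialization of $\mathcal A$ over $[0,1]$, this map is homotopic near infinity to $[h]$. For unitary local monodromies, the exponents can be chosen to serve as the parabolic weights. The non-abelian Hodge correspondence then provides such a trivialization [Si1, Ko]. In that case, the statement below is also the Higgs bundle form of the conjecture.

Let $D_i$ be the boundary components of a projective simple normal crossing compactification of $\mathcal M$. The conjecture does not depend on the compactification [MMS]. We may therefore blow up the boundary and assume that $\mathbb D$ is simplicial. Put $d_i(\rho)=-\log\operatorname{dist}(\rho,D_i)$, for a metric of diameter less than one. As $\rho\to\infty$, the point with barycentric coordinates $d_i/\sum_jd_j$ approaches $\mathbb D$. Retracting it onto $\mathbb D$ defines $\kappa(\rho)$.

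**Theorem 6.1.** *There is a homotopy equivalence $e:\mathbb D\to\mathbb S$ such that $e\circ\kappa$ and $\sigma$ are homotopic outside a compact subset of $\mathcal M$.*

*Proof.* Identify $\mathbb S$ with the unit sphere. Put $v_\rho(f)=|f(\rho)|^{1/\log|\rho|}$.

We claim that there are a finite set $\mathcal O'\subset\mathcal O$ and $\varepsilon>0$ such that, for $\rho,\rho'$ outside a compact set,
$$|v_\rho(f)-v_{\rho'}(f)|<\varepsilon\ \text{ for all }f\in\mathcal O'\quad\Longrightarrow\quad|\sigma(\rho)-\sigma(\rho')|<\tfrac14. \tag{6.1}$$
Otherwise, a diagonal argument gives two sequences going to infinity with the same limit $v$ and different limits of $\sigma$. Apply Theorem 3.4 with $R_\nu=\log|\rho_\nu|$. Since $\max_iv(f_i)>1$, the two sequences have the same nonzero limiting spectral curve. So their limits of $\sigma$ agree, a contradiction.

Choose an integer $m$ with $\exp(-m)<\varepsilon/3$. Blow up the boundary so that the fractional ideal $(1,f_1,\dots,f_l)$ becomes the sheaf of a divisor $D_\infty$. For each $f\in\mathcal O'$, then principalize the fractional ideal generated by $f$ and the ideal of $mD_\infty$. All these ideals are trivial on $\mathcal M$, so $\mathcal M$ is unchanged. We obtain
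$$\log|\rho|=\sum_i a_id_i+O(1),\qquad \log\max(|f|,|\rho|^{-m})=\sum_i a_{f,i}d_i+O(1),$$
with all $a_i>0$.

Thus $\max(v_\rho(f),\exp(-m))$ differs by $o(1)$ from a continuous function of $\kappa(\rho)$. By (6.1), $\mathbb D$ has a finite open cover $\{W_a\}$ such that, outside a compact set, $\sigma$ oscillates by at most $1/4$ on each $\kappa^{-1}(W_a)$.

The image under $\kappa$ of any neighbourhood of infinity is dense in $\mathbb D$. Choose a value $\sigma_a$ of $\sigma$ on each of these preimages, and a partition of unity $\chi_a$ subordinate to $\{W_a\}$. Define
$$e=\frac{\sum\chi_a\sigma_a}{|\sum\chi_a\sigma_a|}.$$
Then $|e\circ\kappa-\sigma|\le1/2$ outside a compact set, so these maps are homotopic.

It remains to prove that $e$ is a homotopy equivalence. Write each $D_i$ as a difference of very ample divisors. On $\mathbb T$, this gives
$$d_i=\log\max_a|P_{i,a}|-\log\max_b|Q_{i,b}|+O(1)$$
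for finite collections of Laurent polynomials. By (2.4) and Lemma 2.2, for $|y|=1$ and almost every $\theta$, the point $\kappa(e^{Ry+i\theta})$ converges to a point $j(y)\in\mathbb D$. The map $j$ is continuous.

Along the same paths, $\sigma\to[\beta(y)]$. Hence $|e(j(y))-[\beta(y)]|\le1/2$, and $e\circ j$ is homotopic to $y\mapsto[\beta(y)]$. The latter map is a homeomorphism of spheres, by Theorem 5.5. By Su's theorem [Su], $\mathbb D$ is homotopy equivalent to $S^{2d-1}$. Therefore $\deg e=\pm1$, and $e$ is a homotopy equivalence. ∎
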